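# Sharp upper bounds for convex hypersurfaces in manifolds with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,g)$ be a compact Riemannian manifold of dimension $4\le n\le 6$ with nonnegative Ricci curvature, whose boundary has all principal curvatures at least $1$. We prove that
$$\int_{\partial M}(\mathrm H-1)\,d\sigma\ \le\ (n-2)\,|\mathbb S^{n-1}|,$$
where $\mathrm H$ is the mean curvature, and that equality holds only for the Euclidean unit ball. It follows that the ball uniquely maximizes the boundary area, the total mean curvature and the volume in this class. The area bound is a conjecture of Xiaodong Wang, which to our knowledge was known only for $n\le3$. The main tool is a Laplacian comparison for the chordal distance along the boundary, valid in every dimension. The conjecture is left open for $n\ge7$.

## 1. Introduction and main results

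If the boundary of a bounded domain $\Omega\subset\mathbb R^n$ has all principal curvatures at least $1$, then its Gauss map is an expanding diffeomorphism. Therefore
$$|\partial\Omega|\ \le\ |\mathbb S^{n-1}|, \tag{1.1}$$
with equality only for the unit ball.

Several inequalities in the opposite direction survive under a Ricci curvature bound. Agostiniani, Fogagnolo and Mazzieri [AFM] showed that every smooth bounded domain in a complete noncompact manifold with $\mathrm{Ric}\ge0$ satisfies
$$\int_{\partial\Omega}\Big|\frac{\mathrm H}{n-1}\Big|^{n-1}d\sigma\ \ge\ \mathrm{AVR}(g)\,|\mathbb S^{n-1}|,$$
where $\mathrm{AVR}(g)$ is the asymptotic volume ratio. Their work was followed by the sharp isoperimetric inequality in all dimensions [Br], by the Minkowski inequality for outward minimizing sets [BFM], and by an extension to metric spaces [GV]. In $\mathbb R^3$, the Minkowski lower bound on $\int|\mathrm H|$ is now known for all closed embedded surfaces [FM, LL].

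These are lower bounds, and on manifolds they draw on the geometry at infinity. An upper bound such as (1.1) has to come from the region that the hypersurface encloses. Wang proposed that the same curvature assumption suffices.

**Conjecture** (Wang [Wa]). *Let $(M,g)$ be a compact $n$-manifold with $\mathrm{Ric}\ge0$, whose boundary has all principal curvatures at least $1$. Then $|\partial M|\le|\mathbb S^{n-1}|$.*

For $n=2$ this follows from the Gauss–Bonnet formula. For $n=3$ the boundary is a sphere, and one combines Xia's estimate $\lambda_1(\partial M)\ge n-1$ [Xi] with Hersch's inequality [He]. Neither argument extends to higher dimensions.

If the sectional curvature is nonnegative, the Gauss equation and Bishop's theorem give the conclusion in every dimension. The related problem for Alexandrov spaces, posed by Lytchak, was solved by Petrunin [Pe]. Under $\mathrm{Ric}\ge0$ alone, the Gauss equation gives no lower bound on the intrinsic Ricci curvature of $\partial M$, and this is the difficulty. Non-sharp bounds for the boundary measure are contained in [BNS]. An approach to the conjecture through a nonlinear boundary value problem is studied in [Wa, GHW].

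*Throughout the paper, $M$ is smooth, compact and connected, $\Sigma=\partial M$ is nonempty, and $m=n-1$. We denote by $\nu$ the outer unit normal, by $\mathrm h=\langle \mathrm D\nu,\cdot\rangle$ the second fundamental form, and by $\mathrm H$ its trace.*

We prove the conjecture, in a stronger form, in the first three open dimensions.

**Theorem 1.1** (Total mean curvature bound). *Let $4\le n\le6$, and assume that $\mathrm{Ric}\ge0$ on $M$ and $\mathrm h\ge g_\Sigma$ on $\Sigma$. Then*
$$\int_\Sigma(\mathrm H-1)\,d\sigma\ \le\ (n-2)\,|\mathbb S^{n-1}|. \tag{1.2}$$
*Equality holds if and only if $(M,g)$ is isometric to the closed unit ball $\mathbb B^n\subset\mathbb R^n$.*

**Corollary 1.2** (Wang's conjecture for $4\le n\le6$). *Under the same assumptions,*
$$|\Sigma|\le|\mathbb S^{n-1}|,\qquad \int_\Sigma \mathrm H\,d\sigma\le(n-1)|\mathbb S^{n-1}|,\qquad |M|\le|\mathbb B^n|.$$
*Equality in any one of these forces $(M,g)$ to be isometric to $\mathbb B^n$.*

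No topological assumption is made, and $M$ need not lie in a complete manifold with $\mathrm{Ric}\ge0$. The hypothesis on $\mathrm h$ cannot be weakened to $\mathrm H\ge n-1$, as long capped cylinders in $\mathbb R^n$ show.

We stress that the conjecture is not settled here in full. Nothing is claimed for $n\ge7$, and the Appendix shows that our argument, as it stands, fails for $n=8$.

The idea is easiest to see in dimension four. Fix $x\in\Sigma$, and let $f$ be the restriction to $\Sigma$ of the distance from $x$ in $M$. Set $w=\sqrt{1-|\nabla f|^2}$, the cosine of the angle at which a minimizing geodesic from $x$ meets the normal. The ordinary Laplacian of $f$ on $\Sigma$ is not controlled by the Ricci curvature of $M$. A nonlinear one is:
$$\operatorname{div}_\Sigma\Big(\frac{\nabla f}{w}\Big)\ \le\ \frac m{fw}-\frac1{w^2}-(\mathrm H-1). \tag{1.3}$$
For $m=3$ we integrate (1.3) and use the identity
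$$\frac{4w}{f^3}-\frac3{fw}+\frac1{w^2}=\frac{(2w-f)^2(w+f)}{f^3w^2}.$$
This gives $\int_\Sigma(\mathrm H-1)\le4\int_\Sigma wf^{-3}$. By Bishop's comparison, the last integral is at most the measure $|\mathbb S^3|/2$ of the inward directions at $x$, and (1.2) follows.

In the other dimensions we multiply (1.3) by a function of $f$, and we use both endpoints of each geodesic. For almost every $y\in\Sigma$ there is a unique minimizing geodesic $\gamma:[0,d]\to M$ from $x$ to $y$. We write
$$t=\frac d2,\qquad w=\langle\dot\gamma(d),\nu(y)\rangle,\qquad w'=-\langle\dot\gamma(0),\nu(x)\rangle .$$
On the unit ball, $t=w=w'$.

Call a function $K\in C^1((0,+\infty))$ a *profile* if $K\ge0$, and $K=O(t^3)$, $\dot K=O(t^2)$ as $t\to0^+$. Given a profile $K$ and a bounded continuous function $\phi:(0,1]\to[0,+\infty)$, set
$$P(t,w)=t^m+\frac{\dot K(t)}2\,\frac{1-w^2}{w}+K(t)\Big(\frac{mw}{2t}-(m-1)-\frac1{w^2}\Big), \tag{1.4}$$
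$$\mathcal B(\phi)=2^m\int_{\mathbb S^m\cap\{\omega_1>0\}}\phi(\omega_1)\,d\omega .$$

**Theorem 1.3** (Chord inequalities). *Let $n\ge3$, $\mathrm{Ric}\ge0$ and $\mathrm h\ge g_\Sigma$. Then, for every $x\in\Sigma$,*
$$\int_\Sigma\Big[1+\frac{K(t)}{t^m}(\mathrm H-m)\Big]d\sigma(y)\ \le\ \int_\Sigma\frac{P(t,w)}{t^m}\,d\sigma(y), \tag{1.5}$$
$$\int_\Sigma\frac{\phi(w')\,w}{t^m}\,d\sigma(y)\ \le\ \mathcal B(\phi). \tag{1.6}$$
*Both are equalities when $M=\mathbb B^n$.*

Theorem 1.1 is thereby reduced to finding $K$ and $\phi$ that satisfy an elementary inequality in three real variables. This use of chords is modelled on Croke's four-dimensional isoperimetric inequality for Cartan–Hadamard manifolds [Cr], and on its reformulation by Kloeckner and Kuperberg as a linear programming problem [KK]. Inequality (1.6) is a standard consequence of Bishop's comparison. What makes an upper bound for the area accessible here is (1.3).

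The paper is organized as follows. Section 2 contains the comparison results for the chordal distance. In Section 3 we prove Theorem 1.3 and reduce Theorem 1.1, including its rigidity statement, to a pointwise inequality. In Section 4 we verify that inequality and deduce Corollary 1.2. The Appendix discusses higher dimensions.

## 2. Distance functions on manifolds with convex boundary

In Sections 2 and 3 we assume $\mathrm{Ric}\ge0$ and $\mathrm h\ge g_\Sigma$. We regard $M$ as a domain in a larger Riemannian manifold, with no curvature condition outside $M$. We use $\mathrm D$ and $\Delta$ for the connection and Laplacian of $M$, and $\nabla$ and $\operatorname{div}$ for operations on $\Sigma$.

We need the classical comparison theorems in the following form. Suppose that a unit speed geodesic $\gamma$ in $M$ has no point conjugate to $\gamma(0)$ on $(0,s)$, and let $J(s)$ be the Jacobian of the exponential map in polar coordinates. Then $J(s)\le s^m$. Equality holds only if all Jacobi fields vanishing at $\gamma(0)$ are of the form $rE(r)$ on $[0,s]$, with $E$ parallel. If $\gamma(s)$ is not conjugate either, the local distance function from $\gamma(0)$ has Laplacian at most $m/s$ at $\gamma(s)$.

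### 2.1. Minimizing chords

Since $\Sigma$ is strictly convex, shortest paths in $M$ are geodesics. They touch $\Sigma$ only at their endpoints, and they do so transversally. Moreover, the distance between nearby points of $M$ agrees with their distance in the larger manifold. A shortest path between two distinct points of $\Sigma$ will be called a *minimizing chord*.

**Lemma 2.1.** *There is $c>0$ such that $w,w'\ge c\,t$ for every minimizing chord. For each $x\in\Sigma$, the function $f=d(x,\cdot)|_\Sigma$ is locally semiconcave on $\Sigma\setminus\{x\}$. At every point $y$ where $f$ is differentiable, the minimizing chord is unique, and*
$$\dot\gamma(d)=\nabla f+w\nu,\qquad |\nabla f|^2=1-w^2. \tag{2.1}$$

*Proof.* Let $\rho$ be the distance from $\Sigma$. By Rolle's theorem, a short chord satisfies $|(\rho\circ\gamma)'|\le Cd$. The convexity assumption then gives $(\rho\circ\gamma)''\le-1/2$. Since $\rho\circ\gamma$ vanishes at both endpoints, $w,w'\ge d/4$. For chords of length bounded below, the estimate follows from transversality and compactness.

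Next, let $z$ be the point of a minimizing chord at a small fixed distance from its endpoint $y$. Near $y$, the function $d(x,z)+d(z,\cdot)$ is smooth and touches $f$ from above at $y$. Its Hessian is bounded locally uniformly in $y\neq x$. This proves semiconcavity.

If $f$ is differentiable at $y$, the same barrier shows that $\nabla f$ is the tangential part of $\dot\gamma(d)$. The normal part is positive, so $\nabla f$ determines $\dot\gamma(d)$ and hence the chord. ∎

### 2.2. Laplacian comparison along the boundary

The next statement is the precise meaning of (1.3).

**Proposition 2.2.** *For every nonnegative Lipschitz function $\chi$ with compact support in $\Sigma\setminus\{x\}$,*
$$-\int_\Sigma\frac{\langle\nabla\chi,\nabla f\rangle}{w}\,d\sigma\ \le\ \int_\Sigma\chi\,\Big(\frac m{fw}-\frac1{w^2}-(\mathrm H-1)\Big)d\sigma. \tag{2.2}$$

*Proof.* For a smooth function $u$ on $\Sigma$ with $|\nabla u|<1$, put $w_u=\sqrt{1-|\nabla u|^2}$. Then
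$$\operatorname{div}\Big(\frac{\nabla u}{w_u}\Big)=\frac1{w_u}\Big(\operatorname{tr}\nabla^2u+\frac{\nabla^2u(\nabla u,\nabla u)}{w_u^2}\Big)=:\mathcal Qu .$$
The right hand side is monotone in $\nabla^2u$. By Alexandrov's theorem, $f$ has a second order Taylor expansion almost everywhere, so $\mathcal Qf$ is defined almost everywhere.

*Step 1: the pointwise estimate.* Let $y$ be a point where the expansion holds, let $\gamma:[0,d]\to M$ be the minimizing chord, and put $z=\gamma(\varepsilon)$ for small $\varepsilon>0$. The index form of $\gamma$ is nonnegative on $[0,d]$, so no point of $\gamma((\varepsilon,d])$ is conjugate to $z$.

Following Calabi [Ca], we consider the smooth function $b=\varepsilon+|\exp_z^{-1}(\cdot)|$ near $y$, where the inverse is the branch determined by $\gamma$. By transversality, the geodesics that define $b$ at nearby points of $\Sigma$ stay in $M$. Hence $b|_\Sigma$ touches $f$ from above at $y$. At this point,
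$$\mathrm Db=\dot\gamma(d),\qquad \mathrm{DD}b(\mathrm Db,\cdot)=0,\qquad \Delta b\le\frac m{d-\varepsilon},$$
and
$$\nabla^2f\ \le\ \nabla^2(b|_\Sigma)=\mathrm{DD}b|_{T\Sigma}-w\,\mathrm h .$$

Choose an orthonormal basis $e_1,\dots,e_m$ of $T_y\Sigma$ with $\nabla f=\sqrt{1-w^2}\,e_1$, and set $E_1=e_1/w$ and $E_i=e_i$ for $i\ge2$. Then
$$w\,\mathcal Qf=\sum_i\nabla^2f(E_i,E_i).$$
By (2.1), the orthogonal projections of the $E_i$ onto $(\mathrm Db)^\perp$ form an orthonormal basis of that space. Consequently $\sum_i\mathrm{DD}b(E_i,E_i)=\Delta b$. On the other hand,
$$\sum_i\mathrm h(E_i,E_i)=\mathrm H+\frac{1-w^2}{w^2}\,\mathrm h(e_1,e_1)\ \ge\ \mathrm H-1+\frac1{w^2}.$$
Letting $\varepsilon\to0$, we obtain
$$\mathcal Qf\ \le\ \frac m{fw}-\frac1{w^2}-(\mathrm H-1)\qquad\text{almost everywhere.} \tag{2.3}$$

*Step 2: integration.* By a partition of unity, we may assume that $\chi$ is supported in a chart. Let $f_j$ be mollifications of $f$ in this chart. By Lemma 2.1, on the support of $\chi$ we have $|\nabla f_j|\le1-\delta$ and $\nabla^2f_j\le Cg_\Sigma$ for large $j$, with $\delta>0$ and $C$ independent of $j$. In particular, $\mathcal Qf_j$ is uniformly bounded above.

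The first and second derivatives of $f_j$ converge almost everywhere to those of $f$. Dominated convergence and Fatou's lemma give
$$-\int_\Sigma\frac{\langle\nabla\chi,\nabla f\rangle}{w}\,d\sigma=\lim_j\int_\Sigma\chi\,\mathcal Qf_j\,d\sigma\ \le\ \int_\Sigma\chi\,\mathcal Qf\,d\sigma .$$
Together with (2.3), this proves (2.2). ∎

### 2.3. Bishop's comparison for chords

Let $S_x^+$ be the open hemisphere of inward unit vectors at $x$.

**Proposition 2.3.** *Inequality (1.6) holds. Suppose that it is an equality for some $\phi>0$, and let $\Sigma'\subset\Sigma$ have full measure. Then almost every $\omega\in S_x^+$ is the initial velocity of a minimizing chord that ends in $\Sigma'$ and satisfies $J(d)=d^m$.*

*Proof.* Send $\omega\in S_x^+$ to the first point where the geodesic with initial velocity $\omega$ returns to $\Sigma$. By transversality, this map is defined and smooth on an open set, and its Jacobian is $|J(d)|/w$. Its critical values form a null set.

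Let $U$ consist of the initial velocities of the minimizing chords that end at points of $\Sigma'$ which are both regular values of this map and differentiability points of $f$. The map is injective on $U$, and the image of $U$ has full measure. On $U$ we have $0<J(d)\le d^m$. The area formula gives
$$\int_\Sigma\frac{\phi(w')\,w}{d^m}\,d\sigma=\int_U\phi(w')\,\frac{J(d)}{d^m}\,d\omega\ \le\ \int_{S_x^+}\phi\big(-\langle\omega,\nu(x)\rangle\big)\,d\omega .$$
Multiplying by $2^m$ yields (1.6). The equality statement can be read from the same formula. ∎

## 3. Proof of the chord inequalities and a criterion

### 3.1. Proof of Theorem 1.3

It remains to prove (1.5). Define $G$ by $G(2t)=K(t)/t^m$. Apply (2.2) to $\chi=\xi(f/\delta)\,G(f)$, where $\xi$ is a cutoff function that vanishes on $[0,1]$ and equals $1$ on $[2,+\infty)$.

Near $x$ we have
$$G(f)=O(f^{3-m}),\qquad G'(f)=O(f^{2-m}),\qquad 1/w=O(1/f).$$
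The term containing $\xi'$ is therefore $O(\delta^{-1}\delta^{3-m}\delta^{-1}\delta^m)=O(\delta)$. All other integrands are $O(f^{1-m})$, which is integrable on $\Sigma$. Letting $\delta\to0$ and using (2.1), we find
$$\int_\Sigma G(f)(\mathrm H-m)\,d\sigma\le\int_\Sigma\Big[G'(f)\frac{1-w^2}w+G(f)\Big(\frac m{fw}-(m-1)-\frac1{w^2}\Big)\Big]d\sigma .$$
Now substitute $f=2t$ and
$$G'(2t)=\tfrac12t^{-m}\big(\dot K-mK/t\big),$$
and add $|\Sigma|$ to both sides. The result is (1.5).

On the unit ball, $f$ is smooth away from $x$, $\mathrm h=g_\Sigma$, $\Delta d(x,\cdot)=m/d$ and $J=d^m$. Every chord is minimizing. Thus all the inequalities used are equalities. ∎

### 3.2. Reduction to a pointwise inequality

**Proposition 3.1.** *Suppose that there are a profile $K$ with $K(t)\ge t^m/(m-1)$ and a bounded continuous function $\phi>0$ such that*
$$P(t,w)+P(t,w')\ \le\ \phi(w)\,w'+\phi(w')\,w\qquad\text{for all }t>0,\ w,w'\in(0,1], \tag{3.1}$$
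*with equality exactly when $t=w=w'$. Then Theorem 1.1 holds in dimension $n=m+1$.*

*Proof.* We first identify $\mathcal B(\phi)$. On the unit ball we have $t=w=w'$ and $\mathrm H=m$, and $P(t,t)=\phi(t)t$ by assumption. The equality cases of (1.5) and (1.6) then give
$$\mathcal B(\phi)=|\mathbb S^m|. \tag{3.2}$$

For general $M$, since $\mathrm H\ge m$, we have
$$1+\frac{K(t)}{t^m}(\mathrm H-m)\ \ge\ \frac{\mathrm H-1}{m-1}.$$
We integrate (1.5) with respect to $x$. The double integral on the right converges absolutely, because $|P(t,w)|\le Ct$ by Lemma 2.1. Exchanging $x$ and $y$ preserves $t$ and exchanges $w$ with $w'$. Hence
$$\begin{aligned}\frac{|\Sigma|}{m-1}\int_\Sigma(\mathrm H-1)\,d\sigma&\le\frac12\iint_{\Sigma\times\Sigma}\frac{P(t,w)+P(t,w')}{t^m}\,d\sigma\,d\sigma\\&\le\iint_{\Sigma\times\Sigma}\frac{\phi(w')\,w}{t^m}\,d\sigma\,d\sigma\ \le\ |\Sigma|\,|\mathbb S^m|,\end{aligned}$$
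where we used (3.1), (1.6) and (3.2). This is (1.2).

The unit ball attains equality. Conversely, suppose that equality holds. Then we can choose $x\in\Sigma$ such that (1.6) is an equality and $t=w=w'$ for almost every $y$. By Proposition 2.3, almost every $\omega\in S_x^+$ is the initial velocity of a minimizing chord of length $-2\langle\omega,\nu(x)\rangle$, along which Bishop's comparison is an equality. By continuity, this is true for every $\omega\in S_x^+$.

These chords are the images under $\exp_x$ of the chords through the origin of the open unit ball
$$B=\{v\in T_xM:\ |v+\nu(x)|<1\}.$$
Equality in Bishop's comparison shows that $\exp_x$ is a local isometry on $B$. It is injective on $B$, since an interior point of a minimizing chord is joined to $x$ by only one shortest path. Its image is the interior of $M$, since every interior point lies on a geodesic from $x$ before that geodesic returns to $\Sigma$. Passing to metric completions, we conclude that $M$ is isometric to $\mathbb B^n$. ∎

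## 4. Proof of the total mean curvature bound

We now construct $K$ and $\phi$ for $m=3,4,5$. Taking $w=w'$ in (3.1) shows that $P(\cdot,w)$ must attain its maximum at $t=w$. The condition $\partial_tP=0$ at $t=w$ reads
$$(1-t^2)\ddot K-\Big(\frac2t+(m-2)t\Big)\dot K-mK+2m\,t^m=0,\qquad 0<t\le1. \tag{4.1}$$
This equation dictates all the choices below.

### 4.1. Dimensions four and six

For $m=3$, take $K=t^3/2$ and $\phi=1/4$. Substitution in (1.4) gives
$$\frac w4-P(t,w)=\frac{(w-t)^2(w+2t)}{4w^2}.$$

For $m=5$, take $K=t^5/4+t^3/8$ and $\phi=1/16$. Then
$$P(t,w)=\frac{t^2w}8-\frac{t^3}2+\frac{10t^4+3t^2}{16\,w}-\frac{2t^5+t^3}{8\,w^2},$$
and so
$$\frac w{16}-P(t,w)=\frac{(w-t)^2\,(w+2t+4t^3-2t^2w)}{16\,w^2}.$$
The last factor is positive, because $2t^2w\le2t^2\le t+t^3$.

In both cases $K\ge t^m/(m-1)$, and $P(t,w)\le\phi\,w$ with equality only for $t=w$. The hypotheses of Proposition 3.1 follow.

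### 4.2. Dimension five: the profile

Let $m=4$. Here the solution of (4.1) that we need is not a polynomial, and $\phi$ is not constant. Set
$$Y(t)=\sum_{j\ge0}c_j(1-t^2)^j,\qquad c_0=1,\qquad c_{j+1}=\frac{2j^2+j+2}{2(j+1)(j+2)}\,c_j .$$
Since $c_j=O(j^{-5/2})$, the function $Y$ is positive and continuous on $[0,1]$, and it is analytic near each point of $(0,1]$. It solves the homogeneous equation associated with (4.1). Therefore
$$K(t)=\frac{t^4}3+\frac{2t^2}{15}-\frac1{15}+\frac{Y(t)}{15\,Y(0)},\qquad 0\le t\le1,$$
solves (4.1) and vanishes at $0$.

At the origin, the homogeneous equation has an even power series solution starting with $1$ and an odd one starting with $t^3$. Thus $K$ is analytic at $0$. The equation and the condition $K(0)=0$ then force $K=O(t^3)$.

Write
$$K=t^3k,\qquad \eta=\dot k,\qquad \zeta=4\eta+t\dot\eta .$$
These functions are smooth on $[0,1]$. Equation (4.1) and its derivative become
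$$L_0k:=(1-t^2)\ddot k+\Big(\frac4t-8t\Big)\dot k-16k=-8t, \tag{4.2}$$
$$L_1\eta:=(1-t^2)\ddot\eta+\Big(\frac4t-10t\Big)\dot\eta-\Big(\frac4{t^2}+24\Big)\eta=-8. \tag{4.3}$$
From (4.2) we also get $\eta(0)=0$ and $\eta(1)=2-4k(1)$.

**Lemma 4.1.** *On $[0,1]$ we have*
$$\eta\ge\frac t2-\frac{t^2}4,\qquad \frac7{32}+\frac{t^2}5\le k\le\frac{13}{48}+\frac{t^2}4-\frac{t^3}{12},\qquad \frac{1+t}2\,\zeta\le\frac{1+6t}5 .$$

*Proof.* We use the following maximum principle. A function $u$, smooth on $[0,1]$, is nonnegative in either of these two cases:

- $L_1u\le0$ and $u(0)=0$;
- $L_0u\le0$ and $\dot u(0)=0$.

Indeed, a negative interior minimum is impossible. At $t=1$ the second order coefficient vanishes and the first order coefficient is negative, which excludes a negative minimum there. In the second case, a negative minimum at $0$ is excluded because $L_0u(0)=5\ddot u(0)-16u(0)$.

Now
$$L_1\Big(\frac t2-\frac{t^2}4\Big)+8=\frac{13-34t+23t^2}2>0,$$
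$$L_0\Big(\frac7{32}+\frac{7t^2}{20}-\frac{3t^3}{20}\Big)+8t=\frac{t\,(53-119t+69t^2)}{10}\ge0,$$
since both quadratic polynomials have negative discriminant. This proves the lower bounds for $\eta$ and $k$.

In particular $\eta(1)\ge1/4$, so $k(1)\le7/16$. The upper bound for $k$ follows from $k(t)=k(1)-\int_t^1\eta$.

Finally, put $\lambda=\zeta/t$. Equation (4.2) says that $(1-t^2)\lambda=4t\eta+16k-8t$. Differentiating, we get
$$\frac d{dt}\big[(1-t^2)^3\lambda\big]=(1-t^2)^2(4\eta-8)\ \ge\ -8(1-t^2)^2 .$$
Since $\int_t^1(1-s^2)^2ds=(1-t)^3(3t^2+9t+8)/15$, it follows that
$$\frac{1+t}2\,\zeta\ \le\ \frac{4t\,(3t^2+9t+8)}{15(1+t)^2}.$$
The right hand side is at most $(1+6t)/5$. After clearing denominators, this is the inequality
$$3-8t+3t^2+6t^3=\tfrac32(2t-1)^2(t+1)+\tfrac12(3-7t+6t^2)>0 .\qquad∎$$

We extend $K$ to a $C^1$ function on $(0,+\infty)$ by
$$K(t)=At^4+Bt^2\quad\text{for }t\ge1,\qquad A=1-\tfrac32k(1),\qquad B=\tfrac52k(1)-1 .$$
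Lemma 4.1 gives $2/5<k(1)\le7/16$. Hence
$$A>\tfrac13,\qquad B>0,\qquad 5A+3B=2. \tag{4.4}$$
Moreover, $7/32+t^2/5\ge t/3$. Thus $K$ is a profile and $K\ge t^4/3$ everywhere.

### 4.3. Dimension five: the pointwise inequality

For $0<t\le1$ define
$$\phi(t)=\frac{P(t,t)}t=t^3+\frac{t(1-t^2)}2\,\eta+\frac{1-5t^2}2\,k .$$
By (4.2) and Lemma 4.1,
$$\dot\phi=3tk-t^2-\eta\ \le\ \frac t{16}+\frac{t(1-t)^3}4\ \le\ \frac1{16}. \tag{4.5}$$
The last step uses $t(1-t)^2\le1/4$.

**Lemma 4.2.** *For $t,w\in(0,1]$,*
$$w\,\phi(w)-P(t,w)\ \ge\ \frac{E(t,w)}{16},\qquad E(t,w):=\frac{(w-t)^2(w+2t)}{w^2},$$
*with equality only if $t=w$. For $t>1$ and $w\in(0,1]$, we have $P(t,w)<P(1,w)$.*

*Proof.* Differentiating (1.4) gives
$$w^2\,\partial_tP=\Big(-\frac{\ddot K}2+\frac{2\dot K}t-\frac{2K}{t^2}\Big)w^3+(4t^3-3\dot K)\,w^2+\frac{\ddot K}2\,w-\dot K. \tag{4.6}$$
For $t\le1$, equation (4.1) says that this cubic in $w$ vanishes at $w=t$. Dividing by $w-t$, we find
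$$w^2\,\partial_tP=t\,(w-t)\,Q,\qquad Q=(3+w^2)k+(1+w^2)\,t\eta-\frac w2(1+tw)\,\zeta .$$

We claim that $Q>3/8$. Put $a=3k+t\eta-3/8$ and $b=k+t\eta$. Since $k>3/16$, we have $a\ge b>0$, and therefore $a+w^2b\ge w(a+b)$. By Lemma 4.1,
$$a+b\ge\frac12+\frac{13}{10}t^2,\qquad \frac w2(1+tw)\,\zeta\le w\,\frac{1+6t}5 .$$
Consequently
$$Q-\frac38\ \ge\ \frac w{10}\,(3-12t+13t^2)\ >\ 0 .$$

The first assertion follows from
$$P(w,w)-P(t,w)=\int_t^w\frac{s(w-s)\,Q(s,w)}{w^2}\,ds,\qquad \int_t^w\frac{s(w-s)}{w^2}\,ds=\frac{E(t,w)}6 .$$

For $t\ge1$, the right hand side of (4.6) equals
$$R(t,w)=Bw^3+\big((4-12A)t^3-6Bt\big)w^2+(6At^2+B)\,w-4At^3-2Bt .$$
Using (4.4), we obtain
$$R(1,w)=(w-1)\big(Bw^2+(B-2A)w+4A+2B\big)\le0,$$
$$\partial_tR=\big((12-36A)t^2-6B\big)w^2+12At(w-t)-2B<0 .$$
Hence $\partial_tP<0$ for $t>1$. ∎

Letting $t\to0$ in Lemma 4.2 gives $\phi\ge1/16$. In particular, $\phi$ is positive.

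We next check that
$$E(t,w)+E(t,w')\ \ge\ (w-w')^2\qquad\text{for }t,w,w'\in(0,1]. \tag{4.7}$$
Assume $w'\le w$. Since $E(t,w)\ge(w-t)^2$, and likewise for $w'$, inequality (4.7) is immediate unless $w'<t<w$. In that case,
$$E(t,w)\ge(1+2t)(w-t)^2,\qquad E(t,w')\ge\frac3t\,(t-w')^2 .$$
Because $\frac1{1+2t}+\frac t3\le1$ on $[0,1]$, the Cauchy–Schwarz inequality gives (4.7).

Combining Lemma 4.2 with (4.7) and (4.5), we obtain for $t\le1$
$$\begin{aligned}P(t,w)+P(t,w')&\le w\phi(w)+w'\phi(w')-\frac{(w-w')^2}{16}\\&\le w\phi(w)+w'\phi(w')-(w-w')\big(\phi(w)-\phi(w')\big)\\&=\phi(w)\,w'+\phi(w')\,w .\end{aligned}$$
Equality holds exactly when $t=w=w'$. For $t>1$ the inequality is strict, by the last assertion of Lemma 4.2. Thus the hypotheses of Proposition 3.1 hold for $m=4$.

### 4.4. Conclusion

*Proof of Theorem 1.1.* Apply Proposition 3.1, using Section 4.1 for $n=4,6$ and Sections 4.2–4.3 for $n=5$. ∎

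*Proof of Corollary 1.2.* Since $\mathrm H-1\ge n-2$, inequality (1.2) implies $|\Sigma|\le|\mathbb S^{n-1}|$. Adding this to (1.2) gives the bound on $\int_\Sigma\mathrm H$.

For the volume, the Heintze–Karcher comparison [HK] yields
$$|M|\ \le\ \int_\Sigma\int_0^{m/\mathrm H}\Big(1-\frac{s\,\mathrm H}m\Big)^m ds\,d\sigma=\frac mn\int_\Sigma\frac{d\sigma}{\mathrm H}\ \le\ \frac{|\Sigma|}n\ \le\ |\mathbb B^n| .$$
Equality in any of the three bounds forces equality in (1.2), so the rigidity statement of Theorem 1.1 applies. ∎

## Appendix: the method in higher dimensions

Theorem 1.3 holds in every dimension, but the reduction of Section 3.2 has a limited range.

Suppose that a $C^2$ profile $K$ and a bounded continuous function $\phi\ge0$ satisfy (3.1), and that they give the sharp constant $\mathcal B(\phi)=|\mathbb S^m|$. Testing on the unit ball shows that (3.1) is an equality along $t=w=w'$. Hence $K$ solves (4.1), and $\phi(t)=P(t,t)/t$.

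By the maximum principle used in Lemma 4.1, equation (4.1) has at most one solution that vanishes at $0$ and is $C^2$ up to $t=1$. For $m=7$ this solution is
$$K(t)=\frac{t^7}6+\frac{7\,t^5}{78}+\frac{5\,t^3}{156}.$$
It gives
$$\phi(1)=1-\frac72K(1)=-\frac1{104}<0,$$
whereas (1.6) requires $\phi\ge0$. So no such pair exists for $n=8$. This is an obstruction to the argument and not a counterexample to the conjecture. We have not decided whether the argument can be carried out for $n=7$.
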